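\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=3cm,left=2cm,right=2cm]{geometry}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{CUE level statistics for two random unitary matrices\\ joined by a single bond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a system made of two parts of dimensions $p\le q$, with evolution operator $U=(u\otimes v)g$. Here $u$ and $v$ are independent Haar unitary matrices and $g$ is an arbitrary unitary coupling with entangling power $\gamma$. We prove that as $p\to\infty$ the rescaled eigenphases of $U$ converge to the sine process, provided $q/p\le\gamma^4p^{\alpha}$ for some fixed $\alpha<1/6$. For random unitary matrices associated to a graph in which one colour consists of two large cliques of similar size, it follows that the local statistics are those of CUE if and only if the graph is connected. The dimension of a single subsystem need not grow. In particular, one fixed entangling two--qubit gate between two random registers of $m$ qubits produces the CUE level spacing distribution as $m\to\infty$.
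\end{abstract}

\section{Introduction}

Random unitary matrices are standard models of the evolution of a periodically driven chaotic quantum system. In the absence of time--reversal symmetry the reference model is the {\sl circular unitary ensemble} (CUE). Its eigenphases, rescaled to unit mean spacing, converge to the {\sl sine process} \cite{Mehta}.

A CUE matrix couples all degrees of freedom at once. Kondratiuk and \.Zyczkowski \cite{KZ} introduced structured ensembles, in which independent Haar matrices act only on the cliques of a coloured graph. On the basis of numerical data they conjectured that connectivity of the graph is enough for CUE statistics. For two uncoupled large Haar matrices the limit is known to be Poissonian \cite{TSKZZ,Tk}.

Such ensembles are now studied as random Floquet circuits. Chan, De Luca and Chalker \cite{CDC} obtained the CUE form factor at fixed times when the dimension of every site tends to infinity, and Liao and Galitski \cite{LG} gave a field--theoretic argument in the same large--dimension limit. For dual--unitary circuits the form factor at fixed times was derived rigorously in \cite{BKP}. Fixed times do not resolve individual levels. Closest to our setting is the ensemble of two CUE matrices with a diagonal coupling, introduced by Srivastava et al.\ \cite{STLKB}. Its transition from Poisson to CUE statistics has been described by perturbative, asymptotic and numerical methods \cite{STLKB,FK}. We know of no published proof of the sine law for any of these ensembles.

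The purpose of this work is to prove the conjecture of \cite{KZ}, on the scale of the level spacing, for graphs containing two large cliques. The subsystems may be qubits, and the cliques may be joined by just one bond. The coupling may also be deterministic, and it enters only through its entangling power. This regime differs from the limit of large local dimension, since even the distribution of $\Tr U$ need not approach that of CUE.

We identify the limit by the theorem of Bourgade and Huang \cite{BH}, according to which loop equations characterize the sine process. That theorem was combined with eigenvector estimates for regular graphs in \cite{HHW} and for polynomials of Wigner matrices in \cite{GHW}. Our main task is to supply the eigenvector estimate for a matrix which may contain only of order $N$ random parameters, $N$ being its size. We do it by a first--moment bound on approximate eigenvectors, an idea inspired by the work of Backhausz and Szegedy \cite{BS} on regular graphs.

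The model is defined in section 2. Section 3 contains the results on the spectrum and reduces them to a statement on eigenvectors, which is proved in section 4. Section 5 collects some remarks, and the entangling power of a connected graph is estimated in the Appendix.

\section{Graphs with two large cliques and the corresponding matrices}

\subsection{One colour of the graph consists of two cliques}
\label{sec:graph}

Let the vertices of a graph represent subsystems, each of dimension at least two. As in \cite{KZ}, every colour defines a partition of the vertices into cliques and describes one time step. In this step an independent Haar unitary matrix acts on each clique. The evolution operator is the product over all colours, whose number is arbitrary.

We assume that one colour consists of exactly two cliques, $A$ and $B$, of total dimensions $p\le q$. A cyclic permutation of the time steps preserves the spectrum. We may therefore write the evolution operator on ${\cal H}=\C^p\otimes\C^q$, of dimension $N=pq$, as
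\begin{equation}
U=hg,\qquad h=u\otimes v .
\label{model}
\end{equation}
Here $h$ is distributed according to the Haar measure on $K=U(p)\times U(q)$, and $g$ collects the remaining steps. The graph is connected if and only if a clique of some other colour meets both $A$ and $B$.

\subsection{Entangling power measures the strength of the coupling}

From now on $g$ in (\ref{model}) is any deterministic unitary matrix, unless a graph is mentioned. We regard a vector $x\in{\cal H}$ as a $p\times q$ matrix, so that $hx=uxv^T$. Its Schatten norms are denoted by $\|x\|_2$, $\|x\|_6$ and $\|x\|_\infty$, and we put
\[
P_m(x)=\Tr(xx^\dagger)^m .
\]
For a unit vector, $P_2$ is the purity of the reduced state. The {\sl entangling power} \cite{ZZF} of $g$ reads
\[
\gamma=\gamma(g)=1-\E\,P_2\bigl(g(\varphi\otimes\chi)\bigr),
\]
where $\varphi\in\C^p$ and $\chi\in\C^q$ are independent uniform unit vectors. Our only assumption is that, for a fixed $\alpha\in(0,1/6)$,
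\begin{equation}
q/p\ \le\ \gamma^4\,p^{\alpha}.
\label{cond}
\end{equation}
It implies $\gamma\ge p^{-1/24}$ and $N\le p^3$. Throughout, $p$ is large, and constants denoted by $C$ do not depend on $p$, $q$ or $g$.

\section{Spectral properties of the coupled matrices}

\subsection{Convergence to the sine process}

Let $U\psi_j=e^{i\theta_j}\psi_j$, with orthonormal $\psi_j$ and $-\pi<\theta_1\le\dots\le\theta_N\le\pi$. Denote by $\Xi$ the point process of the numbers $N\theta_j/2\pi$, extended to the real line with period $N$. It is stationary, because the global phase of $u$ is uniform. The spacings are $S_j=N(\theta_{j+1}-\theta_j)/2\pi$, where $\theta_{N+1}=\theta_1+2\pi$.

\begin{theorem}
\label{main}
Along any sequence of triples $(p,q,g)$ satisfying (\ref{cond}) with $p\to\infty$, the process $\Xi$ converges in distribution to the determinantal process with kernel $\sin\pi(x-y)/\pi(x-y)$. Its correlation measures of all orders converge vaguely. The mean spacing distribution $\E\,N^{-1}\sum_j\delta_{S_j}$ converges weakly to the Gaudin distribution, that is, to the limiting spacing law of CUE.
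\end{theorem}

\begin{corollary}
\label{cor}
Consider a sequence of graphs as in section \ref{sec:graph}, with $p\to\infty$ and $q\le p^{1+\alpha_0}$ for a fixed $\alpha_0<1/6$.
\begin{itemize}
\item {\bf Disconnected graphs.} The process $\Xi$ converges to the Poisson process.
\item {\bf Connected graphs.} The process $\Xi$ converges to the sine process, and the mean spacing distribution converges to the Gaudin distribution.
\end{itemize}
\end{corollary}

In the first case $U$ is a tensor product of two independent CUE matrices, and the statement is the theorem of Tkocz \cite{Tk}. The second case is deduced from Theorem \ref{main} in the Appendix.

The simplest example consists of $2m$ qubits, with
\begin{equation}
U=\bigl(W_{1,\dots,m}\otimes W_{m+1,\dots,2m}\bigr)\,V_{m,m+1},\qquad m\to\infty .
\label{qubits}
\end{equation}
By Eq.~(\ref{spect}) of the Appendix, the gate $V$ may be any fixed entangling gate, for instance CNOT. The corollary also covers the ring and the chain of four subsystems studied in \cite{KZ}. It covers their three--chain with outer dimensions $n\to\infty$ and any central dimension between $2$ and $n^{\alpha_0}$.

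In the ensemble of \cite{STLKB} with $p=q$, the matrix $g$ is diagonal with independent phases $\phi_{ij}$. If their common law is fixed and not concentrated at one point, then
\[
\gamma=1-N^{-2}\sum_{i,i',j,j'}e^{i(\phi_{ij}-\phi_{i'j}+\phi_{i'j'}-\phi_{ij'})}+O(1/p)\ \longrightarrow\ 1-|\E e^{i\phi}|^4>0
\]
in probability. Hence Theorem \ref{main} applies there as well.

\subsection{Exact loop equations}

Let $\rho_j^A$ and $\rho_j^B$ be the reduced states of $\psi_j$, and let $\sigma=1/p+1/q$. Define
\begin{equation}
Q_{ij}=\sigma^{-1}\bigl(\Tr\rho_i^A\rho_j^A+\Tr\rho_i^B\rho_j^B\bigr)-1 .
\label{Q}
\end{equation}
For $w\in\C\setminus\mathbb R$ put
\[
a_j(w)=\frac1N\cot\Bigl(\frac{\theta_j}2-\frac wN\Bigr),\qquad b_j(w)=\partial_wa_j(w),\qquad s(w)=\sum_ja_j(w).
\]
Then $s$ is a Nevanlinna function with $s(\bar w)=\overline{s(w)}$. Its representing measure is the counting measure of $\Xi$ dilated by $\pi$. For vectors $c,c'\in\C^N$ we write
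\[
{\cal E}(c,c')=\sum_{i,j}c_ic'_j\,(Q_{ij}-\delta_{ij}).
\]

\begin{lemma}
For all non--real $w,w_1,\dots,w_d$, with $d\ge0$,
\begin{align}
&\E\Bigl[\Bigl(s(w)^2+1-\frac1N+{\cal E}\bigl(a(w),a(w)\bigr)\Bigr)\prod_{l=1}^d s(w_l)\Bigr]\nonumber\\
&\qquad+\sum_{l=1}^d\E\Bigl[\Bigl(\sum_ja_j(w)b_j(w_l)+{\cal E}\bigl(a(w),b(w_l)\bigr)\Bigr)\prod_{l'\ne l}s(w_{l'})\Bigr]=0 .
\label{loop}
\end{align}
\end{lemma}

\begin{proof}
Let $X_\nu$ run over the operators $Y\otimes1$ and $1\otimes Y'$, where $Y$ and $Y'$ run over Hilbert--Schmidt orthonormal bases of traceless Hermitian matrices of orders $p$ and $q$. Completeness of these bases gives
\begin{gather}
\sum_\nu\langle\psi_i|X_\nu|\psi_i\rangle\langle\psi_j|X_\nu|\psi_j\rangle=\sigma Q_{ij},\qquad
\sum_\nu|\langle\psi_i|X_\nu|\psi_j\rangle|^2=\sigma(1+Q_{ij}-\delta_{ij}),\label{gram}\\
\sum_\nu\Tr X_\nu^2=\sigma(N^2-N).\nonumber
\end{gather}
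Let $D_\nu$ be the derivative along $U\mapsto e^{itX_\nu}U$. This flow preserves the law of $U$, so $\E D_\nu F=0$ for every smooth $F$.

The matrix $M=i(e^{-2iw/N}U+1)(e^{-2iw/N}U-1)^{-1}$ has eigenvalues $Na_j(w)$. It satisfies $D_\nu M=-\frac12(M-i)X_\nu(M+i)$. Consequently $D_\nu s(w)=-\frac N2\sum_jb_j(w)\langle\psi_j|X_\nu|\psi_j\rangle$, and (\ref{gram}) yields
\begin{align*}
\sum_\nu D_\nu\Tr(X_\nu M)&=-\frac{\sigma N^2}2\Bigl(s(w)^2+1-\frac1N+{\cal E}\bigl(a(w),a(w)\bigr)\Bigr),\\
\sum_\nu\Tr(X_\nu M)\,D_\nu s(w_l)&=-\frac{\sigma N^2}2\Bigl(\sum_ja_j(w)b_j(w_l)+{\cal E}\bigl(a(w),b(w_l)\bigr)\Bigr).
\end{align*}
It remains to take $F=\Tr(X_\nu M)\prod_ls(w_l)$ and to sum over $\nu$.
\end{proof}

We thus need to know that $Q$ is close to the identity, at least for nearby levels. Introduce the parameters
\begin{equation}
\ell=c_0\gamma^2p,\qquad \varepsilon=100/\ell,\qquad \omega=p^{2\alpha-1/3},
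\label{par}
\end{equation}
where $c_0\in(0,1)$ is an absolute constant chosen in section \ref{sec:proof}. Note that $c_0p^{11/12}\le\ell\le p\le N\varepsilon$ and $\omega\to0$.

\begin{proposition}
\label{prop}
Assume (\ref{cond}). The following statements hold with probability at least $1-e^{-\sqrt p}$.
\begin{itemize}
\item[(a)] Every arc of length $\varepsilon$ contains at most $CN\varepsilon$ eigenphases.
\item[(b)] $|Q_{ij}-\delta_{ij}|\le C\omega$ whenever $\theta_i$ and $\theta_j$ are at distance at most $2\varepsilon$ on the circle.
\end{itemize}
\end{proposition}

The proof is given in section 4.

\subsection{From the loop equations to the sine process}

We use the following special case of \cite[Theorem 1.9]{BH}. Let $s_N$ be random Nevanlinna functions whose representing measures are locally finite counting measures, and let $s_N(w)$ have finite moments of all orders. Suppose that for every $d\ge0$, uniformly on compact subsets of $\C\setminus\mathbb R$,
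\begin{equation}
\E\Bigl[(s_N(w)^2+1)\prod_{l=1}^ds_N(w_l)\Bigr]+\sum_{l=1}^d\E\Bigl[\partial_{w_l}\frac{s_N(w)-s_N(w_l)}{w-w_l}\prod_{l'\ne l}s_N(w_{l'})\Bigr]\ \longrightarrow\ 0 .
\label{BH}
\end{equation}
Then these measures converge in distribution to the sine process of intensity $1/\pi$.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eta_0>0$. All spectral parameters below satisfy $|\im w|\ge\eta_0$ and $|\re w|\le1/\eta_0$. Constants may depend on $\eta_0$ and on the order of the moments considered. The formulae for $|\cot|$ and $\im\cot$ give
\begin{equation}
|a_j(w)|\le C,\qquad |b_j(w)|\le\frac{|\im a_j(w)|}{\eta_0},\qquad |a_j(w)|\le\frac1{N|\sin(\theta_j/2-\re w/N)|}.
\label{elem}
\end{equation}
We write $|c|_1$ and $|c|_2$ for the $\ell^1$ and $\ell^2$ norms on $\C^N$, and put $\omega'=\omega^{1/2}\log N$.

\medskip\noindent{\it Step 1: the error terms.}
Let $c$ and $c'$ be vectors of the form $a(w)$ or $b(w)$, possibly with different arguments. We claim that on the event of Proposition \ref{prop},
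\begin{equation}
|{\cal E}(c,c')|\le C\omega'(1+|c|_1)(1+|c'|_1).
\label{err}
\end{equation}
By (\ref{gram}) the matrix $Q$ is real and positive semidefinite. It defines a seminorm $|c|_Q$ with $|\sum c_ic'_jQ_{ij}|\le|c|_Q|c'|_Q$. If $c$ is supported on eigenphases from an arc of length $2\varepsilon$, part (b) gives $|c|_Q^2\le|c|_2^2+C\omega|c|_1^2$.

Split $c$ into a near part, supported on $|\theta_j|\le\varepsilon$, and pieces supported on $m\varepsilon<\pm\theta_j\le(m+1)\varepsilon$ with $m\ge1$. By (a) and (\ref{elem}), the $m$-th piece has at most $CN\varepsilon$ entries, each bounded by $C/(mN\varepsilon)$. Since $1/(N\varepsilon)\le\omega$, its seminorm is at most $C\omega^{1/2}/m$. The whole far part therefore has seminorm at most $C\omega'$, while the near part has seminorm at most $2|c|_1$. The two near parts contribute at most $C\omega|c|_1|c'|_1$ to ${\cal E}$. Finally, the sum of $|c_jc'_j|$ over far indices is at most $C/(N\varepsilon)$. This proves (\ref{err}).

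Outside the event of Proposition \ref{prop} all terms in (\ref{loop}) are bounded by a power of $N$. Their contribution to the expectations is $o(1)$.

\medskip\noindent{\it Step 2: moments of $s$.}
We bound the moments using the loop equations themselves, as was done for $\beta$--ensembles in \cite{BMP}. Fix $m\ge2$ and let ${\cal S}=\sup_{\eta\ge\eta_0}\|s(i\eta)\|_{L^{2m}}$, which is finite. By stationarity the law of $s(w)$ does not depend on $\re w$.

Let $w=i\eta$ and $y_j=N|\theta_j|/2$. We have $|a_j(i\eta)|\le1/N+C/(y_j+\eta)$, while $\im a_j(i\eta')\ge C^{-1}\eta'/(y_j^2+\eta'^2)$ for $\eta'\le N$. Hence
\[
|a(i\eta)|_1\le C+C\sum_{l\ge0:\ 2^l\eta\le N}\im s(i2^l\eta),
\]
and so
\begin{equation}
\bigl\|\,1+|a(w)|_1\bigr\|_{L^{2m}}\le C(1+{\cal S})\log N .
\label{l1}
\end{equation}
Apply (\ref{loop}) with $m-2$ of the points $w_l$ equal to $w$ and $m$ of them equal to $\bar w$. The term containing $s(w)^2$ becomes $\E|s(w)|^{2m}$. By (\ref{elem}),
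\[
\Bigl|\sum_ja_j(w)b_j(w_l)\Bigr|\le C|s(w)|,\qquad |b(w_l)|_1\le C|a(w)|_1 .
\]
Using (\ref{err}), (\ref{l1}) and $|s|\le|a|_1$, and taking the supremum over $\eta$, we obtain
\[
{\cal S}^{2m}\le C{\cal S}^{2m-2}+C\omega'(\log N)^{2m}(1+{\cal S})^{2m}+o(1).
\]
As $\omega'(\log N)^{2m}\to0$, it follows that ${\cal S}\le C$.

\medskip\noindent{\it Step 3: the limit.}
By (\ref{err}), (\ref{l1}) and H\"older's inequality, all terms of (\ref{loop}) containing ${\cal E}$ now tend to zero. The addition formula for the cotangent gives
\[
\sum_ja_j(w)a_j(w')=\frac1N\cot\Bigl(\frac{w'-w}N\Bigr)\bigl(s(w')-s(w)\bigr)-\frac1N .
\]
For bounded $y$, the function $N^{-1}\cot(y/N)-1/y$ and its derivative are $O(N^{-2})$. Differentiating with respect to $w'$, we find on compact sets
\[
\sum_ja_j(w)b_j(w')=\partial_{w'}\frac{s(w)-s(w')}{w-w'}+O(N^{-2})\bigl(|s(w)|+|s(w')|\bigr).
\]
Thus (\ref{loop}) implies (\ref{BH}), and $\Xi$ converges to the sine process.

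The number of points in a fixed interval is at most $C\im s(i)$. All its moments are therefore bounded, and the correlation measures converge. For a continuous, compactly supported function $f$, stationarity gives
\[
\E\,\frac1N\sum_jf(S_j)=\E\sum_{y\in\Xi\cap[0,1)}f(y^+-y),
\]
where $y^+$ is the point following $y$. The sum on the right is continuous at almost every configuration of the sine process, and it is uniformly integrable. Its expectation converges to the integral of $f$ against the Gaudin distribution. The latter has total mass one, so the convergence is weak.
\end{proof}

\section{Eigenvectors of the coupled matrices}

We shall show that all vectors in a short spectral window have nearly the same purity. A typical point of a $K$--orbit has its purity moved by $g$ towards the Haar value, whereas an approximate eigenvector must keep its purity. The two facts can be combined, because approximate eigenvectors turn out to behave like typical points of their orbits.

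\subsection{Purity after a single step}

For a function $F$ on ${\cal H}$ let $TF(x)=\E_hF(ghx)$. The function $TF$ is $K$--invariant. Define
\[
H=P_2-\pi_0P_1^2,\qquad \pi_0=\frac{p+q}{N+1},
\]
where $\pi_0$ is the mean purity of a uniform unit vector. The first identity below expresses a known relaxation property of gates interlaced with random local unitaries, cf.\ \cite{JMZL}.

\begin{lemma}
\label{drift}
We have $TH=(1-\kappa)H$ with $\gamma\le\kappa\le2\gamma$, and
\begin{equation}
TP_3\le(1-\gamma/4)P_3+C\gamma P_1^3/p^2 .
\label{P3}
\end{equation}
\end{lemma}

\begin{proof}
The $K$--invariant polynomials of degree $(2,2)$ in $(x,\bar x)$ are spanned by $P_2$ and $P_1^2$. Those of degree $(3,3)$ are spanned by $P_3$, $P_1P_2$ and $P_1^3$. The operator $T$ preserves both spaces and commutes with multiplication by $P_1$. It also commutes with the Laplacian $\Delta=\sum_{i,j}\partial_{x_{ij}}\partial_{\bar x_{ij}}$, for which
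\begin{gather*}
\Delta P_2=2(p+q)P_1,\qquad \Delta P_1^2=2(N+1)P_1,\qquad \Delta P_3=3(p+q)P_2+3P_1^2,\\
\Delta(P_1P_2)=(N+4)P_2+2(p+q)P_1^2,\qquad \Delta P_1^3=3(N+2)P_1^2 .
\end{gather*}
Each of the two spaces thus contains exactly one harmonic polynomial up to a factor. These are $H$ and
\[
H_3=P_3-\lambda P_1P_2-\lambda'P_1^3,\qquad \lambda=\frac{3(p+q)}{N+4}\le\frac6p,\qquad \lambda'=\frac{3-2\lambda(p+q)}{3(N+2)}=O(p^{-2}).
\]
Therefore $TH=(1-\kappa)H$ and $TH_3=(1-\kappa_3)H_3$ for some numbers $\kappa$ and $\kappa_3$. Evaluation at a unit product vector gives
\[
\kappa(1-\pi_0)=\gamma,\qquad \kappa_3(1-\lambda-\lambda')=\E\bigl[1-P_3(g(\varphi\otimes\chi))\bigr]-\lambda\gamma .
\]
For unit vectors $P_2^2\le P_3\le P_2$, so the last expectation lies between $\gamma$ and $2\gamma$. Hence $\gamma\le\kappa\le2\gamma$ and $\gamma/2\le\kappa_3\le3\gamma$. Now
\[
TP_3=P_3-\kappa_3H_3-\lambda\kappa P_1H\le(1-\gamma/2)P_3+C\gamma\bigl(P_1P_2/p+P_1^3/p^2\bigr).
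\]
Since $P_1P_2/p\le(P_3\cdot P_1^3/p^2)^{1/2}$, the inequality of arithmetic and geometric means yields (\ref{P3}).
\end{proof}

\begin{lemma}
\label{conc}
There is an absolute constant $C_0$ with the following property. For $2\le\ell\le p$ let ${\cal B}$ be the set of those $y\in{\cal H}$ which violate at least one of the inequalities
\begin{equation}
\|gy\|_6\le(TP_3(y))^{1/6}+C_0\sqrt{\ell/p}\,\|y\|_6,\qquad |P_2(gy)-TP_2(y)|\le C_0\sqrt{\ell/p}\,\|y\|_6^4 .
\label{good}
\end{equation}
Then $\Prob_h(hx\in{\cal B})\le2e^{-\ell}$ for every $x\in{\cal H}$.
\end{lemma}

\begin{proof}
The Haar measure on $U(n)$ satisfies a logarithmic Sobolev inequality with a constant of order $1/n$ in the Hilbert--Schmidt metric \cite{MM}. By tensorization and the moment estimate of \cite{AS}, smooth real functions on $K$ obey
\begin{equation}
\|F-\E F\|_{L^t}\le C\sqrt{t/p}\;\bigl\||\nabla F|\bigr\|_{L^t},\qquad t\ge2 .
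\label{AS}
\end{equation}
Let $\mu=\|x\|_6>0$. The differential of the map $h\mapsto ghx$ has norm at most $\sqrt2\|x\|_\infty\le\sqrt2\mu$. So $F_1=\|ghx\|_6$ satisfies $|\nabla F_1|\le\sqrt2\mu$, and $\E F_1\le(TP_3(x))^{1/6}$ by Jensen's inequality.

The rank of $x$ is at most $p$, so $P_1^3/p^2\le P_3$. Then (\ref{P3}) gives $\E F_1\le C\mu$, and (\ref{AS}) gives $\|F_1\|_{L^{3\ell}}\le C\mu$. The gradient of $P_2$ at $y$ has norm $4\|y\|_6^3$. Hence $F_2=P_2(ghx)$ satisfies $|\nabla F_2|\le C\mu F_1^3$. Applying (\ref{AS}) with $t=\ell$ we get
\[
\|F_1-\E F_1\|_{L^\ell}\le C\sqrt{\ell/p}\,\mu,\qquad \|F_2-\E F_2\|_{L^\ell}\le C\sqrt{\ell/p}\,\mu^4 .
\]
Markov's inequality completes the proof, since $TP_m$ and $\|\cdot\|_6$ are constant on orbits.
\end{proof}

\subsection{Approximate eigenvectors are typical on their orbits}

Let $\xi\in{\cal H}$ be a Gaussian vector with density $\pi^{-N}e^{-\|\xi\|_2^2}$, independent of $U$. For $r$ close to one, $(1-rU)^{-1}\xi$ is a random approximate eigenvector of $U$. The next lemma holds for every unitary $g$, and its constants do not depend on the dimensions.

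\begin{lemma}
\label{dec}
Let $0<r<1$ and $Z=e^{2/(1-r)}$. Then $\E|\det(1-rU)|^{\pm2}\le Z$. If a Borel set ${\cal B}$ satisfies $\Prob_h(hx\in{\cal B})\le\beta$ for all $x$, then
\begin{equation}
\E_U\Bigl[\Prob_\xi\bigl((1-rU)^{-1}\xi\in{\cal B}\bigr)^{1/2}\Bigr]\le\beta^{1/4}Z .
\label{deceq}
\end{equation}
\end{lemma}

\begin{proof}
We expand determinants in characters, as in \cite{BG}. By the Cauchy identities, the symmetric power ${\rm Sym}^m{\cal H}$ and the exterior power $\Lambda^m{\cal H}$ are multiplicity--free representations of $K$. Each has at most ${\sf p}(m)$ irreducible components, where ${\sf p}(m)$ is the number of partitions of $m$. Moreover,
\[
\sum_m{\sf p}(m)r^{2m}=\prod_{j\ge1}(1-r^{2j})^{-1}\le\exp\frac{\pi^2}{6(1-r^2)}\le Z .
\]
Let $\Pi_\tau$ be the projectors onto the components of $\Lambda^m{\cal H}$. Schur orthogonality gives
\[
\E|\Tr\Lambda^mU|^2=\sum_\tau\frac{\|\Pi_\tau(\Lambda^mg)\Pi_\tau\|_2^2}{\Tr\Pi_\tau}\le{\sf p}(m),
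\]
and the same argument applies to ${\rm Sym}^m$. Now expand
\[
\det(1-rU)=\sum_m(-r)^m\Tr\Lambda^mU,\qquad \det(1-rU)^{-1}=\sum_mr^m\Tr{\rm Sym}^mU .
\]
Terms of different degrees are orthogonal, because the global phase of $U$ is uniform. This proves the first claim.

For the second claim consider the kernel
\[
\Phi(x,y)=\pi^{-N}e^{-(1-r)^2(\|x\|_2^2+\|y\|_2^2)/2}\;\E_h\,e^{-r\|x-hy\|_2^2}.
\]
The last factor is a constant multiple of $\int f_x(\zeta)f_y(\zeta)\,d\zeta$, where $f_x(\zeta)=\E_he^{-2r\|hx-\zeta\|_2^2}$. Therefore $\Phi(x,y)^2\le\Phi(x,x)\Phi(y,y)$. We also have
\[
\Phi(x,gx)=\pi^{-N}\,\E_U\,e^{-\|(1-rU)x\|_2^2}.
\]
The first claim, applied with $g=1$, now gives $\int\Phi(x,x)\,dx=\E|\det(1-rh)|^{-2}\le Z$. Since $\Phi(x,x)$ is $K$--invariant, $\int_{\cal B}\Phi(x,x)\,dx\le\beta Z$. A change of variables and the Cauchy--Schwarz inequality lead to
\begin{align*}
\E_U\Bigl[|\det(1-rU)|^{-2}\,\Prob_\xi\bigl((1-rU)^{-1}\xi\in{\cal B}\bigr)\Bigr]&=\int_{\cal B}\Phi(x,gx)\,dx\\
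&\le\Bigl(\int_{\cal B}\Phi(x,x)\,dx\Bigr)^{1/2}\Bigl(\int\Phi(gx,gx)\,dx\Bigr)^{1/2}\le\beta^{1/2}Z .
\end{align*}
One more application of the Cauchy--Schwarz inequality, with $\E|\det(1-rU)|^2\le Z$, gives (\ref{deceq}).
\end{proof}

\subsection{Purity in a short spectral window}
\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Choose $c_0$ in (\ref{par}) so that $C_0\sqrt{\ell/p}\le\gamma/96$. Put
\[
r=1-\varepsilon,\qquad r'=1-2\varepsilon,\qquad G=(1-rU)^{-1},\qquad R=\sqrt{N/\varepsilon}.
\]
The bound $\gamma\ge p^{-1/24}$ implies
\begin{equation}
\sqrt\varepsilon\le C\gamma p^{-1/3}.
\label{small}
\end{equation}
We apply Lemma \ref{dec} to the set ${\cal B}$ of Lemma \ref{conc}. Here $Z\le e^{\ell/50}$ for both radii, so the right side of (\ref{deceq}) is at most $e^{-\ell/5}$. By Markov's inequality, with probability at least $1-3e^{-\ell/10}$ the matrix $U$ satisfies
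\begin{equation}
\Prob_\xi(G\xi\in{\cal B})\le e^{-\ell/5},\qquad |\det(1-rU)|^{-2}\le e^\ell,\qquad |\det(1-r'U)|^2\le e^\ell .
\label{event}
\end{equation}
Fix such a matrix $U$. We first treat the window $|\theta_j|\le2\varepsilon$.

\medskip\noindent{\it Step 1: the number of levels.}
For $|z|=1$ one has $|1-rz|^2=(1-r)^2+r|1-z|^2$. It follows that
\[
\frac{|1-r'z|^2}{|1-rz|^2}\ge\frac{r'}r\Bigl(1+\frac{3\varepsilon^2}{|1-rz|^2}\Bigr).
\]
Take logarithms, use $\log(1+3y)\ge y$ for $0\le y\le1$, and sum over the eigenvalues. By (\ref{event}),
\[
\varepsilon^2\Tr GG^\dagger\le N\log(r/r')+2\ell\le4N\varepsilon .
\]
Each level in the window contributes at least $1/9$ to the left side. The window thus contains at most $36N\varepsilon$ levels.

\medskip\noindent{\it Step 2: the purity of $G\xi$.}
Call $\xi$ {\sl regular} if $\|\xi\|_2\le2\sqrt N$, $\|G\xi\|_2\le3R$ and $G\xi\notin{\cal B}$. We have $\Tr GG^\dagger\le4R^2$ and $\sqrt\ell\,\|G\|_\infty\le\sqrt\ell/\varepsilon\le R$. Gaussian concentration and (\ref{event}) therefore show that $\xi$ is irregular with probability at most $3e^{-\ell/5}$.

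Let $\xi$ be regular, and put $\Psi=G\xi$ and $\mu=\|\Psi\|_6$. Then
\begin{equation}
\|\Psi-U\Psi\|_2\le\|\xi\|_2+\varepsilon\|\Psi\|_2\le5R\sqrt\varepsilon ,
\label{appr}
\end{equation}
and $U\Psi$ has the same singular values as $g\Psi$.

Suppose that $\mu\ge C_1Rp^{-1/3}$, where $C_1$ is a sufficiently large constant. Then (\ref{P3}) gives $TP_3(\Psi)\le(1-\gamma/8)\mu^6$. By (\ref{appr}) and the first inequality in (\ref{good}),
\[
\mu-5R\sqrt\varepsilon\le\|g\Psi\|_6\le(1-\gamma/48)\mu+\gamma\mu/96 ,
\]
so that $\mu\le480R\sqrt\varepsilon/\gamma$. In view of (\ref{small}), we have in either case
\[
\mu\le CRp^{-1/3}.
\]
The norm $\|\cdot\|_6$ obeys a bound of the same form on the whole segment joining $\Psi$ and $U\Psi$. Lemma \ref{drift} and the second inequality in (\ref{good}) now give
\begin{align*}
\kappa|H(\Psi)|=|P_2(\Psi)-TP_2(\Psi)|&\le|P_2(\Psi)-P_2(U\Psi)|+|P_2(g\Psi)-TP_2(\Psi)|\\
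&\le C(Rp^{-1/3})^3R\sqrt\varepsilon+C\gamma(Rp^{-1/3})^4 .
\end{align*}
Using (\ref{small}) and $\kappa\ge\gamma$, we conclude that
\begin{equation}
|H(G\xi)|\le CR^4p^{-4/3}\qquad\text{for every regular }\xi .
\label{HG}
\end{equation}

\medskip\noindent{\it Step 3: an arbitrary vector in the window.}
Let $\psi$ be any unit vector in the span of the $\psi_j$ with $|\theta_j|\le2\varepsilon$. Then $\|(1-rU)\psi\|_2\le3\varepsilon$. Put $t=\sqrt\ell/(60\varepsilon)$ and $\zeta=t(1-rU)\psi$, so that $\|4\zeta\|_2^2\le\ell/25$.

For any Borel set $\Omega$ and any vector $y$, the Cauchy--Schwarz inequality applied to the ratio of Gaussian densities gives
\[
\Prob(\xi+y\in\Omega)\le\Prob(\xi\in\Omega)^{1/2}e^{\|y\|_2^2}.
\]
Each of the five vectors $\xi+j\zeta$, $j=0,\dots,4$, is thus irregular with probability at most $\sqrt3\,e^{-\ell/10+\ell/25}<1/5$. Hence there is a vector $\xi$ for which all five are regular.

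As $H$ is a homogeneous real polynomial of degree four and $G\zeta=t\psi$,
\[
24\,t^4H(\psi)=\sum_{j=0}^4(-1)^j\binom4jH\bigl(G(\xi+j\zeta)\bigr).
\]
By (\ref{par}) and (\ref{cond}), $R^4/t^4=CN^2/\ell^4=C\,(q/p\gamma^4)^2\le Cp^{2\alpha}$. Therefore (\ref{HG}) implies
\begin{equation}
|H(\psi)|\le C\omega/p
\label{Hpsi}
\end{equation}
simultaneously for all such $\psi$.

\medskip\noindent{\it Step 4: pairs of eigenvectors.}
Note that $\pi_0=\sigma N/(N+1)$ and $\sigma\ge1/p$. For a level in the window we have $\sigma(1+Q_{jj})=2\pi_0+2H(\psi_j)$. For two different levels, expanding $P_2$ gives
\[
\int_0^{2\pi}H(\psi_i+e^{i\phi}\psi_j)\,\frac{d\phi}{2\pi}=H(\psi_i)+H(\psi_j)+2\bigl[\sigma(1+Q_{ij})-\pi_0\bigr].
\]
In both cases (\ref{Hpsi}) yields $|Q_{ij}-\delta_{ij}|\le C\omega$.

Finally, $e^{-i\vartheta}U$ has the same law as $U$ for every $\vartheta$. Apply the above to a grid of $O(\ell)$ angles $\vartheta$ with spacing at most $\varepsilon$. Every arc of length $2\varepsilon$ lies in one of the resulting windows. The total probability of failure is at most $C\ell e^{-\ell/10}\le e^{-\sqrt p}$.
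\end{proof}

\section{Concluding remarks}

We have shown that two large Haar matrices of similar size have CUE local statistics as soon as they are coupled by a gate whose entangling power is not too small. For graphs with two such cliques this settles the local spectral part of the conjecture of \cite{KZ}, with no condition on the number of bonds between the cliques and no need for the subsystems to be large.

The result is not a consequence of $U$ being close to a Haar matrix. The space ${\cal H}\otimes{\cal H}$ splits into four inequivalent representations of $K$, each of dimension $\frac14N^2(1+O(1/p))$. Schur orthogonality then gives
\[
\E|\Tr U|^4=2(1+\tau)\bigl(1+O(1/p)\bigr),
\]
where $\tau$ is the sum of squares of the operator Schmidt weights of $g$, normalized to sum to one. For the ensemble (\ref{qubits}) there are at most four weights, so $\tau\ge1/4$. This moment is therefore asymptotically at least $5/2$, while its CUE value is $2$.

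Two questions are left unanswered. We do not expect condition (\ref{cond}) to be sharp, as the analysis of \cite{STLKB} suggests that much weaker couplings suffice. Furthermore, Lemma \ref{dec} relies on multiplicity--free decompositions which are specific to two tensor factors. Our argument therefore does not cover graphs without two large cliques, such as a long ring of two--qubit gates.

\section*{Appendix: Entangling power of a connected graph}

On ${\cal H}\otimes{\cal H}$ let $F$ exchange the two copies of $\C^p$, and let $\Pi$ project onto the symmetric subspace. The mean projector onto $(\varphi\otimes\chi)^{\otimes2}$ equals $2(1+F)\Pi/[N(p+1)(q+1)]$. Put $\tilde F=(g\otimes g)^\dagger F(g\otimes g)$. Since $\Tr\tilde F\Pi=\Tr F\Pi$, we get
\begin{equation}
\gamma(g)=\frac{2\Tr[(1-\tilde F)(1+F)\Pi]}{N(p+1)(q+1)}=\frac{\|[F,g\otimes g]\,\Pi\|_2^2}{N(p+1)(q+1)} .
\label{comm}
\end{equation}
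It follows that $\gamma(g^{-1})=\gamma(g)$ and $\gamma(gg')^{1/2}\le\gamma(g)^{1/2}+\gamma(g')^{1/2}$. Moreover, $\gamma$ is unchanged when $g$ is multiplied by an element of $K$.

Let $V=V_0\otimes1$, where $V_0$ acts on a factor $\C^a$ of $\C^p$ and a factor $\C^b$ of $\C^q$. Denote by $\Pi_0$ and $\Pi'$ the symmetric projectors for two copies of $\C^a\otimes\C^b$ and of the remaining factor. Then $\Pi\ge\Pi_0\otimes\Pi'$ and $\Tr\Pi'\ge\frac12(N/ab)^2$. Together with $(p+1)(q+1)\le\frac94N$, Eq.~(\ref{comm}) gives
\begin{equation}
\gamma(V_0\otimes1)\ge\tfrac29\,\gamma(V_0).
\label{spect}
\end{equation}

Suppose next that $V_0$ is Haar distributed and $a,b\ge2$. The function $\gamma(V_0)$ is real analytic, with mean $(a-1)(b-1)/(ab+1)\ge1/5$, so it is almost surely positive. It is also $4$--Lipschitz, so its variance is at most $C/(ab)$ by (\ref{AS}) applied on $U(ab)$. The second fact controls all large values of $ab$, and the first controls the finitely many remaining ones. Hence
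\begin{equation}
\sup_{a,b\ge2}\Prob\bigl(\gamma(V_0)\le t\bigr)\to0\qquad\text{as }t\to0 .
\label{sb}
\end{equation}

Now let the graph be connected. List the gates contained in $g$ in their time order, and let $V=V_0\otimes1$ be the first one which meets both cliques. Then $g=g''Vg'$ with $g'\in K$, and $g''$ is independent of $V$. Let $\tilde V$ be an independent copy of $V$. If both $\gamma(g''V)$ and $\gamma(g''\tilde V)$ are at most $t$, then $\gamma(\tilde V^{-1}V)\le4t$. The matrix $\tilde V^{-1}V$ has the law of $V$, so (\ref{spect}) implies
\[
\Prob\bigl(\gamma(g)\le t\,\big|\,g''\bigr)^2\le\Prob\bigl(\gamma(V_0)\le18t\bigr).
\]
Choose $\alpha\in(0,1/6)$ with $\alpha>\alpha_0$, and take $t=p^{(\alpha_0-\alpha)/4}$. By (\ref{sb}), condition (\ref{cond}) holds with probability tending to one. Theorem \ref{main} holds along every admissible sequence, and hence uniformly in $g$ satisfying (\ref{cond}). Conditioning on $g$ completes the proof of Corollary \ref{cor}.

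\end{document}
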